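\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\Dv}{\langle D_v\rangle}
\newcommand{\Dx}{\langle D_x\rangle}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\ee}{\mathsf{e}}

\begin{document}
\title[The Sobolev Threshold for Vlasov-Maxwell-Boltzmann]{The Sharp Sobolev Threshold for the Vlasov-Maxwell-Boltzmann System in the Whole Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q20, 35Q83; Secondary: 76P05, 82C40}

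\begin{abstract}
We study a two-species plasma of hard spheres near a Maxwellian in $\R^3$. We prove that perturbations which are small in $H^s$ give unique global solutions whenever $s>2$, and that the corresponding statement is false for every $0<s\le 2$.
\end{abstract}

\maketitle

\section{The Vlasov-Maxwell-Boltzmann System}

Let $F_\pm(t,x,v)\ge0$, with $x,v\in\R^3$, be the densities of ions and electrons in a dilute plasma. As in \cite{G03,S}, we set all physical constants equal to one. The densities then satisfy
\begin{equation*}
\partial_tF_\pm+v\cdot\nabla_xF_\pm\pm(E+v\times B)\cdot\nabla_vF_\pm=Q(F_\pm,F_++F_-).
\end{equation*}
The field $U=[E,B]$ solves Maxwell's equations
\begin{gather}
\partial_tE-\nabla\times B=-J,\qquad \partial_tB+\nabla\times E=0,\label{max}\\
\nabla\cdot E=\rho,\qquad\nabla\cdot B=0,\label{con}
\end{gather}
with $\rho=\int(F_+-F_-)dv$ and $J=\int v(F_+-F_-)dv$. Collisions are those of hard spheres:
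\[
Q(G,H)=\int_{\R^3\times S^2}|(u-v)\cdot\omega|\{G(v')H(u')-G(v)H(u)\}\,du\,d\omega,
\]
where $v'=v-[(v-u)\cdot\omega]\omega$ and $u'=u+[(v-u)\cdot\omega]\omega$.

Guo \cite{G03} constructed global solutions near a Maxwellian on the torus. Strain \cite{S} did so in $\R^3$, for data with $N\ge4$ small derivatives in $L^2$. Duan and Strain \cite{DS} found the optimal decay rates, and Li, Yang and Zhong \cite{LYZ} described the spectrum of the linearized system. Other kernels and polynomial tails are treated, in spaces of high regularity, in \cite{DLYZ,CDL}.

The lowest regularity we know of for hard spheres is $H^3$. Jiang and Luo \cite{JL} obtain global solutions on the torus for integers $s\ge3$, uniformly in the Knudsen number. Rougher data are allowed in some electrostatic models: see Deng and Duan \cite{DD} for collision operators which diffuse in $v$, and Jeong and Tae \cite{JT} for the local Vlasov-Poisson problem. For the Euler-Maxwell system, Houamed \cite{H} studies well-posedness and norm inflation by means of trace estimates for waves.

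In this article we determine exactly which Sobolev exponents $s>0$ are allowed in the theorem of \cite{S}. We first recall the perturbative form of the system. Put
\[
\mu=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad F_\pm=\mu+\sqrt\mu f_\pm,\qquad f=[f_+,f_-].
\]
With $q={\rm diag}(1,-1)$, $q_1=[1,-1]$ and $\mathbf m=[\sqrt\mu,\sqrt\mu]$, define
\begin{gather*}
\cF=\cF_U=E+v\times B,\qquad \cT=\cT_U=\partial_t+v\cdot\nabla_x+q\cF\cdot\nabla_v,\\
\Gamma_\pm(g,h)=\mu^{-1/2}Q(\sqrt\mu g_\pm,\sqrt\mu(h_++h_-)),\qquad Lg=-\Gamma(g,\mathbf m)-\Gamma(\mathbf m,g).
\end{gather*}
The kinetic equation becomes
\begin{equation}\label{vb}
\cT f+Lf=E\cdot v\sqrt\mu\,q_1+N,\qquad N=\tfrac q2(E\cdot v)f+\Gamma(f,f),
\end{equation}
and $[\rho,J]=\int[1,v]\sqrt\mu(f_+-f_-)dv$. The orthogonal projection in $L^2_v$ onto the null space of $L$ has the form
\begin{equation}\label{proj}
\PP_\pm f=\{a_\pm+b\cdot v+c(|v|^2-3)\}\sqrt\mu .
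\end{equation}
We write $f^\perp=f-\PP f$ for the microscopic part.

\section{Notation and Main Results}

Let $\jv=(1+|v|^2)^{1/2}$ and $D_x=-i\nabla_x$, $D_v=-i\nabla_v$. The Fourier variables of $x$ and $v$ are $k$ and $\eta$. We write $|\cdot|_2$ for the norm of $L^2_v$. The symbols $(\cdot,\cdot)$, $\|\cdot\|$ and $\|\cdot\|_s$ refer to $L^2$ and $H^s$ on $\R^3_x\times\R^3_v$, or on $\R^3_x$ for functions of $x$ alone. A subscript $\nu$ or $1/\nu$ inserts the weight $\jv^{1/2}$ or $\jv^{-1/2}$. For example, $\|g\|_{s,\nu}=\|\jv^{1/2}g\|_s$ is the norm of $H^s_\nu$. We set
\[
|g|_\infty=\sup_x|g|_2,\qquad |g|_{\infty,\nu}=\sup_x|g|_\nu .
\]
In mixed norms such as $L^2H^s$, the first space refers to time. Constants in $\lesssim$ depend only on $s$.

The energy and the dissipation rate are
\begin{align*}
\cE(t)&=\|f\|_s^2+\|U\|_s^2,\\
\mathcal D(t)&=\|f^\perp\|_{s,\nu}^2+\|\nabla_x\PP f\|_{s-1}^2+\|E\|_{s-1/2}^2+\|\nabla B\|_{s-3/2}^2 .
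\end{align*}
They contain no time derivatives, and $\cE$ contains no velocity weight.

\begin{theorem}\label{main}
Let $s>2$. There are $\epsilon_0,C>0$ with the following property. If $[f_0,E_0,B_0]$ satisfies \eqref{con} and $\cE(0)\le\epsilon_0$, then \eqref{max}--\eqref{vb} has a unique solution with $[f,U]\in C([0,\infty);H^s)$ and $f\in L^2_{loc}([0,\infty);H^s_\nu)$. It obeys
\[
\sup_{t\ge0}\cE(t)+\int_0^\infty\mathcal D(t)\,dt\le C\cE(0).
\]
If $F_\pm\ge0$ initially, then $F_\pm\ge0$ for all time.
\end{theorem}

Higher derivatives need not be small.

\begin{corollary}\label{cor}
Let $2<s<\sigma$. If $\epsilon_0=\epsilon_0(s,\sigma)$ is small enough and the data in Theorem \ref{main} belong to $H^\sigma$, then the solution is continuous and bounded in $H^\sigma$ on $[0,\infty)$. It is classical when $\sigma$ is large.
\end{corollary}

The range $s>2$ cannot be enlarged, even for short times and smooth data.

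\begin{theorem}\label{ill}
Let $0<s\le2$ and $0<\epsilon<1$. There are Schwartz data satisfying \eqref{con}, $F_\pm(0)\ge0$ and $\cE(0)\le\epsilon^2$ for which no distributional solution on $[0,\epsilon]$ with $f\in L^2L^2_\nu$ satisfies $\sup_{[0,\epsilon]}\cE(t)\le\epsilon^{-2}$.
\end{theorem}

The dissipation rate in \cite{JL} controls $E$ in $H^{s-1}$, one derivative below the energy. Ours loses only half a derivative. This agrees with the linearized system, whose waves of high frequency $k$ are damped at a rate comparable to $|k|^{-1}$ \cite{LYZ}. The improvement is needed in the proof.

The main difficulty is the commutator of $\Dx^s$ with $\cF\cdot\nabla_v$. Sobolev's inequality controls it only for $s>5/2$. We gain the missing half derivative in two ways.

For bounded velocities we combine the improved Strichartz estimate of Klainerman and Tataru \cite{KT} with a local smoothing estimate for $f$. The latter comes from the commutator method of Jabin, Lin and Tadmor \cite{JLT}; see also \cite{AL}. For large velocities this would cost a weight. There we use instead that the particles outrun the waves, through an interaction functional of the kind used for dispersive equations in \cite{PV,WZ}.

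These estimates hold on bounded time intervals, and they contain the term $\|E\|_{L^2H^{s-1/2}}$. To sum them over all intervals, we bound that term by observing $f$ near the resonant velocities $k\cdot v=\pm|k|$.

The same resonance is behind Theorem \ref{ill}. A wave which is small in $H^2$ can keep pace with a particle moving faster than light, as this nonrelativistic model allows, and strongly deform the flow around it. The use of a large Lagrangian deformation to produce norm inflation is borrowed from Bourgain and Li \cite{BL}.

Section \ref{s:basic} collects basic estimates and Section \ref{s:lorentz} treats the Lorentz force. Local solutions are built in Section \ref{s:local}. The dissipation is estimated in Section \ref{s:diss}, and Theorem \ref{main} is proved in Section \ref{s:global}. Section \ref{s:ill} contains the proof of Theorem \ref{ill}. Until then we fix $s>2$ and
\[
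\delta=\min\{(s-2)/2,\,1/8\}.
\]

\section{Basic Estimates}\label{s:basic}

We take the following facts from \cite{Gl,G02,G03}; see also \cite[Lemmas 1--3]{S}.

\begin{lemma}\label{known}
We have $\PP\Gamma(g,g)=0$ and $\int Lg\cdot g\,dv\gtrsim|g^\perp|_\nu^2$. Moreover $L=\nu-K$, where $\nu(v)\approx\jv$ has bounded derivatives of every positive order. The operator $K$ and the gain parts of $\Gamma(\cdot,\mathbf m)$ and $\Gamma(\mathbf m,\cdot)$ are bounded on $L^2_v$. For $\theta>0$ and $n\in\mathbb N$,
\begin{gather}
|Kg|_{H^n_v}\le\theta|g|_{H^n_v}+C_{\theta,n}|g|_2,\label{K}\\
|\partial_v^\beta\Gamma(g,h)|_{1/\nu}\le C_\beta\sum_{\beta_1+\beta_2\le\beta}\big(|\partial_v^{\beta_1}g|_\nu|\partial_v^{\beta_2}h|_2+|\partial_v^{\beta_1}g|_2|\partial_v^{\beta_2}h|_\nu\big).\label{gam0}
\end{gather}
\end{lemma}

Interpolating between $L^2$ and the norm with symbol $\theta\langle\eta\rangle^n+C_{\theta,n}$ extends \eqref{K} to real $n>0$. We use freely that
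\[
\|g\|_{s,\nu}\approx\|\Dx^sg\|_\nu+\|\Dv^sg\|_\nu,
\]
and likewise with the weight $1/\nu$ or no weight. For $u=u(x)$ we have the standard product and Sobolev inequalities
\begin{equation}\label{prod}
\begin{split}
\|ug\|_s&\lesssim\|u\|_{L^\infty}\|g\|_s+\|u\|_s|g|_\infty,\qquad |g|_\infty\lesssim\|\Dx\nabla_xg\|,\\
\|\Dx^s(ug)\|&\lesssim\|u\|_{L^\infty}\|\Dx^{s-1}\nabla_xg\|+\|u\|_s|g|_\infty .
\end{split}
\end{equation}
Most of the proof uses the weaker dissipation
\[
D(t)=\|f^\perp\|_{s,\nu}^2+\|\nabla_x\PP f\|_{s-1}^2+\|E\|^2 .
\]

\begin{lemma}\label{nonlin}
We have
\begin{equation}\label{gam}
\|\Gamma(f,f)\|_{s,1/\nu}\lesssim\|f\|_{s,\nu}|f|_\infty+\|f\|_s|f|_{\infty,\nu}.
\end{equation}
With $\cH=N-q\cF\cdot\nabla_vf$,
\begin{equation}\label{NL}
\|N\|_{s,1/\nu}+\|\cF\cdot\nabla_v\PP f\|_s+\|\jv^{-1}\cH\|_{H^s_xH^{-1}_v}\lesssim\sqrt{\cE D}.
\end{equation}
\end{lemma}

\begin{proof}
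Let $f=\sum f^\lambda$ be a Littlewood-Paley decomposition on $\R^6$. Then $\Gamma(f,f)=\sum G^\lambda$, where $G^\lambda=\Gamma(f^\lambda,f^{\le\lambda})+\Gamma(f^{<\lambda},f^\lambda)$. By \eqref{gam0} and Bernstein's inequality, for each integer $n\ge0$,
\[
\|G^\lambda\|_{n,1/\nu}\le C_n\lambda^n\big(\|f^\lambda\|_\nu|f|_\infty+\|f^\lambda\|\,|f|_{\infty,\nu}\big).
\]
Apply this with $n=0$ to the frequencies of $\jv^{-1/2}G^\lambda$ below $\lambda$, and with some $n>s$ to those above. Summation gives \eqref{gam}.

For \eqref{NL}, note that
\[
|f|_{\infty,\nu}\lesssim\sqrt D,\qquad |f|_\infty\lesssim\sqrt\cE,\qquad \|f\|_{s,\nu}\lesssim\sqrt\cE+\sqrt D .
\]
This handles $\Gamma$. For $(E\cdot v)f$ and $\cF\cdot\nabla_v\PP f$, apply the first line of \eqref{prod} to $f^\perp$ and the second to the coefficients in \eqref{proj}. Finally write $\cF\cdot\nabla_vf=\nabla_v\cdot(\cF f)$ and use the second line again.
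\end{proof}

From here on, $I=[t_0,t_1]$ is an interval of length at most one. Time norms are taken over $I$, and
\[
(g,h)_I=\int_I(g,h)\,dt,\qquad \|g\|_S=\|g\|_{L^\infty H^s}+\|g\|_{L^2H^s_\nu}.
\]
For $g\in S$, the energy identities below are justified by a radial cutoff and a radial mollification in $v$. Both commute with $(v\times B)\cdot\nabla_v$.

\begin{lemma}\label{vder}
Let $U\in L^\infty H^s$, $g\in S$ and $\cT g+Lg=G\in L^2H^s_{1/\nu}$. Then $\Dv^sg\in C(I;L^2)$, and for some $c>0$,
\[
\frac d{dt}\|\Dv^sg\|^2+c\|\Dv^sg\|_\nu^2\lesssim\|\Dx^sg\|^2+\|\Dv^sG\|_{1/\nu}^2 .
\]
\end{lemma}

\begin{proof}
The radial multiplier $\Dv^s$ commutes with $\cF\cdot\nabla_v$. Its commutators with $v\cdot\nabla_x$ and $\nu$, applied to $g$, are bounded in $L^2$ by
\[
C\|\Dv^{s-1}\Dx g\|\le\theta\|\Dv^sg\|+C_\theta\|\Dx^sg\|.
\]
By \eqref{K}, so is $\Dv^sKg$. Take $\theta$ small in the energy identity. The same identity shows that the mollifications of $\Dv^sg$ are Cauchy in $C(I;L^2)$.
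\end{proof}

Let $g_\lambda=\Delta_\lambda g$, $\lambda=1,2,4,\dots$, be the Littlewood-Paley decomposition in $x$ alone. The symbol of $\Delta_\lambda$ is supported in $\lambda/2\le|k|\le2\lambda$ for $\lambda\ge2$.

By a \emph{field} we mean a solution $U$ of \eqref{max}, \eqref{con} with arbitrary sources and with $U,\rho,J\in L^\infty H^1$. Its translates, derivatives and dyadic pieces are again solutions. Put
\begin{gather*}
[U]=\|U\|_{L^\infty L^2}+\|J\|_{L^1L^2},\qquad u_\lambda=[U_\lambda]+\lambda^{-1/2}\|\rho_\lambda\|_{L^\infty L^2},\\
\|U\|_{W^\sigma}^2=\sum_\lambda\lambda^{2\sigma}u_\lambda^2 .
\end{gather*}
The energy identity for \eqref{max} gives
\begin{equation}\label{W}
\|U\|_{W^\sigma}\lesssim\|U(t_0)\|_\sigma+\|J\|_{L^1H^\sigma}+\|\rho\|_{L^\infty H^{\sigma-1/4}} .
\end{equation}

\begin{lemma}\label{wave}
Let $U$ be a field and let $g(t,x)$ take values in a Hilbert space. For any fixed $0<\delta\le1/8$,
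\begin{align}
\|U_\lambda\|_{L^2L^\infty}&\lesssim\lambda^{1+\delta}u_\lambda,\label{str}\\
\|U_\lambda g\|_{L^2L^2}&\lesssim\lambda^{1/2}u_\lambda\|g\|_{L^\infty H^{1/2+\delta}},\label{bil}\\
\|Ug\|_{L^2L^2}&\lesssim\|U\|_{W^{1/4}}\|g\|_{L^\infty H^{1+2\delta}} .\label{bil2}
\end{align}
\end{lemma}

\begin{proof}
The first two bounds follow from Bernstein's inequality if $\lambda=1$, so let $\lambda\ge2$. The curl-free part of $E_\lambda$ has $L^2$ norm $\lesssim\lambda^{-1/2}u_\lambda$. For this part they follow from Bernstein's inequality in $L^\infty$ and $L^6$, and from $H^{1/2}\subset L^3$.

By Duhamel's formula it remains to consider half waves $w=e^{\pm it|D|}w_0$ of frequency $\lambda$. We argue as in \cite{KT}. Let $P_\kappa$ localize smoothly to cubes $\kappa$ of side $\theta\le\lambda$ covering the frequency annulus. By stationary phase in the two angular directions, the kernel of $P_\kappa^2e^{\pm it|D|}$ is $O(\theta^3(1+\theta^2|t|/\lambda)^{-1})$. Its time integral over $[-1,1]$ is $O(\lambda\theta\log(1+\theta))$. The $TT^*$ argument gives
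\[
\sum_\kappa\|P_\kappa w\|_{L^2L^\infty}^2\lesssim\lambda\theta\log(1+\theta)\|w_0\|^2 .
\]
The case $\theta=\lambda$ yields \eqref{str}. The products $(P_\kappa w)g_\theta$ are almost orthogonal in $L^2_x$. Hence
\[
\|wg_\theta\|_{L^2L^2}^2\lesssim\lambda\theta\log(1+\theta)\|w_0\|^2\|g_\theta\|_{L^\infty L^2}^2 .
\]
For $\theta>\lambda$ this also holds, by the $L^2L^\infty$ bound. Summing in $\theta$ proves \eqref{bil}.

For \eqref{bil2}, split $g$ at frequency $\lambda^{1/2}$. Put the low part in $L^\infty$ and apply \eqref{bil} to the high part. This bounds $\|U_\lambda g\|_{L^2L^2}$ by $\lambda^{1/4-\delta/2}u_\lambda\|g\|_{L^\infty H^{1+2\delta}}$, which is summable.
\end{proof}

We also need the averaging lemma of DiPerna and Lions \cite{DL}.

\begin{lemma}\label{avg}
If $\partial_tg+v\cdot\nabla_xg=G_0+\nabla_v\cdot G_1$ on $I$, then
\[
\Big\|\int g\,v\sqrt\mu\,dv\Big\|_{L^2H^{1/4}}\lesssim\|g\|_{L^\infty L^2}+\|\jv^{-1}G_0\|_{L^2L^2}+\|\jv^{-1}G_1\|_{L^2L^2}.
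\]
\end{lemma}

In \cite{DL} the equation holds for all $t$, and the average is taken against a function in $C_c^\infty$. To obtain the form above, extend $g$ by free transport and cut off in time. Then use a partition of unity in $v$ and Galilean invariance.

\section{The Lorentz Force}\label{s:lorentz}

Let $j\in\{1,2,3\}$. Call a Lipschitz function $\Phi(t,x_j)$ \emph{admissible} if
\[
0\le\Phi\le1,\qquad\partial_j\Phi\ge0,\qquad|\partial_t\Phi|\le\partial_j\Phi+r(t),\qquad\|r\|_{L^1(I)}\le1 .
\]
The norm which we use for fast particles is
\[
\|g\|_X^2=\|g\|_{L^\infty L^2}^2+\|g\|_{L^2L^2_\nu}^2+\sup_{j,\Phi}\int_I\iint_{|v_j|\ge3}|v_j|\,\partial_j\Phi\,|g|^2\,dx\,dv\,dt .
\]
It is finite for $g\in S$, because $\int\partial_j\Phi\,dx_j\le1$ and $H^1(\R)\subset L^\infty(\R)$.

Fix a smooth, odd, nondecreasing function $\zeta$ with $\zeta=0$ on $[0,2]$ and $\zeta=1$ on $[3,\infty)$. A \emph{test factor} $\Theta$ is either $\Phi(t,x_j)\zeta(v_j)$ with $\Phi$ admissible, or the indicator of a time interval $[t_0,t]\subset I$.

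\begin{lemma}\label{fast}
If $\|U\|_{L^\infty L^\infty}\lesssim1$ and $g\in S$, then
\begin{equation}\label{X}
\|g\|_X^2\lesssim\|g(t_0)\|^2+\|g\|_{L^2L^2_\nu}^2+\sup_\Theta|(\cT g,\Theta g)_I| .
\end{equation}
For every field $V$ and dyadic $m$,
\begin{align}
\int_I\iint_{|v|\ge6}\jv|V||p||g|&\lesssim[V]\,\|\Dx^{1+\delta}p\|_{L^2L^2_\nu}\|g\|_X,\label{f1}\\
\int_I\iint_{|v|\ge6}\jv|V_m||p||g|&\lesssim m[V_m]\,\|p\|_{L^2L^2_\nu}\|g\|_X .\label{f2}
\end{align}
\end{lemma}

\begin{proof}
The indicators control $\|g\|_{L^\infty L^2}$. For $\Theta=\Phi\zeta$ we have
\[
\frac d{dt}(\Theta g,g)=2(\cT g,\Theta g)+((\cT\Theta)g,g).
\]
Since $|v_j|\ge2$ on the support of $\zeta(v_j)$,
\[
\cT\Theta\ge\tfrac12|v_j|\,\partial_j\Phi\,\mathbf 1_{|v_j|\ge3}-r(t)-C\jv .
\]
Integration in time proves \eqref{X}.

Now write $V=[E,B]$, let $x'$ denote the two coordinates other than $x_j$, and put
\[
w(t,x_j)=\int|V|^2dx',\qquad\Phi_0=\int_{-\infty}^{x_j}w .
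\]
Poynting's identity reads $\partial_t|V|^2+2\nabla\cdot(E\times B)=-2E\cdot J$, and $2|E\times B|\le|V|^2$. Thus $|\partial_t\Phi_0|\le w+2\|V\|\|J\|$, and $\Phi_0/[V]^2$ is admissible.

The region $|v|\ge6$ is covered by the three sets $\{|v_j|\ge|v|/2\}$. On each of these $|v_j|\ge3$ and $\jv\lesssim|v_j|$. For fixed $(t,x_j,v)$,
\[
\int|V||p||g|\,dx'\lesssim\|p\|_{H^{1+\delta}_{x'}}\,w^{1/2}\|g\|_{L^2_{x'}} .
\]
The Cauchy-Schwarz inequality gives \eqref{f1}. For \eqref{f2}, apply the same argument to $V_m$, using $\|V_m\|_{L^\infty_{x'}}\lesssim m\,w^{1/2}$ instead.
\end{proof}

Local smoothing at frequency $\lambda$ is measured by
\begin{align*}
\|h\|_{Y_\lambda}&=\|h\|_{L^\infty L^2}+\lambda^{1/2}\|\Dv^{-1/2-\delta}h\|_{L^2L^2},\\
\|g\|_{Z_\lambda}&=\|g\|_X+\|\jv^{-1}g\|_{Y_\lambda} .
\end{align*}
Let $\|\cR\|_{*,\lambda}$ be the least constant $A$ such that, for all $h$ and $g$,
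\begin{equation}\label{dual}
|(\jv^{-1}\cR,h)_I|\le A\|h\|_{Y_\lambda},\qquad\int_I\iint_{|v|\ge6}|\cR||g|\le A\|g\|_X .
\end{equation}
These norms are invariant under translations in $x$, and $\|\cR\|_{*,\lambda}\lesssim\|\cR\|_{L^2L^2_{1/\nu}}$. Split $\Theta g$ with a cutoff in $C_c^\infty(\R^3_v)$ which equals one on $|v|\le6$. Smooth functions of $v$ with bounded derivatives act boundedly on $H_v^{-1/2-\delta}$. Therefore
\begin{equation}\label{pair}
|(\cR,\Theta g)_I|\lesssim\|\cR\|_{*,\lambda}\|g\|_{Z_\lambda}
\end{equation}
for every test factor.

We can now estimate the commutator $\cC_\lambda p=\lambda^s[q\cF\cdot\nabla_v,\Delta_\lambda]p$.

\begin{lemma}\label{comm}
For every field $U$,
\[
\sum_{\lambda\ge2}\|\cC_\lambda p\|_{*,\lambda}^2\lesssim\|U\|_{W^s}^2\|p\|_S^2 .
\]
\end{lemma}

\begin{proof}
Write $\cF_m=\Delta_m\cF$. By \eqref{str} and \eqref{f2},
\begin{equation}\label{lh}
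\|\cF_m\cdot\nabla_vp\|_{*,\lambda}\lesssim m^{1+\delta}u_m\|\nabla_vp\|_{L^2L^2_\nu} .
\end{equation}
Next apply \eqref{bil} to functions with values in $H_v^{3/2+\delta}$:
\[
\|\Dv^{1/2+\delta}(\jv^{-1}\cF_m\cdot\nabla_vp)\|_{L^2L^2}\lesssim m^{1/2}u_m\|p\|_{L^\infty H^{2+2\delta}} .
\]
Together with \eqref{f1}, this gives
\begin{equation}\label{hl}
\|\cF_m\cdot\nabla_vp\|_{*,\lambda}\lesssim(m/\lambda)^{1/2}u_m\|p\|_S\qquad(m>\lambda/8).
\end{equation}

Let $\tilde p_\lambda$ be the sum of the $p_{\lambda'}$ with $\lambda/8\le\lambda'\le8\lambda$. If $m\le\lambda/8$, we may replace $p$ by $\tilde p_\lambda$ in $[\cF_m\cdot\nabla_v,\Delta_\lambda]p$. By Taylor's formula, this commutator is a superposition of products of translates of $\nabla_x\cF_m$ and $\nabla_v\tilde p_\lambda$, with total mass $O(1/\lambda)$. We apply \eqref{lh} to each product.

If $m>\lambda/8$, we apply \eqref{lh} to $\cF_m\cdot\nabla_vp_\lambda$ and \eqref{hl} to $\Delta_\lambda(\cF_m\cdot\nabla_vp)$. Altogether,
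\[
\|\cC_\lambda p\|_{*,\lambda}\lesssim\lambda^{s-1}\|\nabla_v\tilde p_\lambda\|_{L^2L^2_\nu}\sum_mm^{2+\delta}u_m+\|p\|_S\sum_{m>\lambda/8}\Big(\frac\lambda m\Big)^{s-1/2}m^su_m .
\]
Since $2+\delta<s$, the lemma follows by taking the $\ell^2$ norm in $\lambda$.
\end{proof}

The next lemma controls $Z_\lambda$. The factor $R^{-1}$ in its second estimate will be essential in Section \ref{s:diss}.

\begin{lemma}\label{smooth}
Let $U$ be a field with $\|U\|_{W^s}\le1$. Let $g\in S$ have $x$-frequencies in $\lambda/2\le|k|\le2\lambda$, with $\lambda\ge2$, and suppose that
\[
\cT g=H(t,x)\cdot v\sqrt\mu\,q_1+\cR .
\]
For dyadic $R\ge1$ put
\begin{align*}
\bb&=\|g(t_0)\|+\|g(t_1)\|+\|g\|_{L^2L^2_\nu}+\lambda^{-1}\|\nabla_vg\|_{L^2L^2}+\|\cR\|_{*,\lambda},\\
\ee&=\lambda^{-1/2}\|H\|_{L^2L^2},\qquad\ell_R=(\lambda/R)^{1/2}\|\langle D_v/R\rangle^{-3/2}(\jv^{-1}g)\|_{L^2L^2} .
\end{align*}
Then $\|g\|_{Z_\lambda}\lesssim\bb+\ee$ and $\ell_R^2\lesssim(\bb+R^{-1}\ee)(\bb+\ee)$.
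\end{lemma}

\begin{proof}
Put $h=\jv^{-1}g$ and $z=\|g\|_{Z_\lambda}+\sup_R\ell_R$, which is finite. The function $\zeta(v_j)\jv v\sqrt\mu$ is Schwartz. So \eqref{X} and \eqref{pair} give
\begin{equation}\label{gX}
\|g\|_X^2\lesssim\bb^2+\bb z+\ee\ell_1 .
\end{equation}

Consider the bounded symmetric operator
\[
\cM=\lambda^{-1}A(D_v)\cdot D_x,\qquad A(\eta)=\eta\,(R^2+|\eta|^2)^{-1/2},
\]
acting on functions of frequency $\lambda$. We have
\begin{equation}\label{mor}
\frac d{dt}(\cM h,h)=2(\cT h,\cM h)+([v\cdot\nabla_x,\cM]h,h)+([q\cF\cdot\nabla_v,\cM]h,h).
\end{equation}
The first commutator has the symbol
\[
-\lambda^{-1}k\cdot\nabla A(\eta)k\le-\frac\lambda{4R}\langle\eta/R\rangle^{-3}.
\]
Its contribution, integrated over $I$, is at most $-\ell_R^2/4$.

For the second commutator, write
\[
\lambda[\cF\cdot\nabla_v,\cM]=\sum_l[\cF\cdot\nabla_v,A_l(D_v)]D_{x_l}-\sum_lA_l(D_v)(D_{x_l}\cF)\cdot\nabla_v .
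\]
The field $A$ is equivariant under rotations, so $[\cF\cdot\nabla_v,A_l(D_v)]$ has norm at most $|B|$ on $L^2_v$. Also $\|\nabla U\|_{L^2L^\infty}\lesssim1$ by \eqref{str}, and $\|\jv\nabla_vh\|\lesssim\|\nabla_vg\|+\|g\|$. The last term of \eqref{mor} therefore contributes $O(\bb^2+\bb z)$.

Finally,
\[
\cT h=\jv^{-1}\cR+q(E\cdot\nabla_v\jv^{-1})g+\jv^{-1}H\cdot v\sqrt\mu\,q_1 .
\]
We have $\|\cM h\|_{Y_\lambda}\lesssim\|h\|_{Y_\lambda}$, so the first two terms contribute $O(\bb z+\bb^2)$. Since $|A(\eta)|\le|\eta|/R$, the third contributes $O(R^{-1}\ee\ell_1)$. The boundary terms in \eqref{mor} are $O(\bb^2)$. Hence
\begin{equation}\label{lR}
\ell_R^2\lesssim\bb^2+\bb z+R^{-1}\ee z .
\end{equation}

Now $\langle\eta\rangle^{-1-2\delta}\lesssim\sum_RR^{-1-2\delta}\langle\eta/R\rangle^{-3}$, so $\|h\|_{Y_\lambda}\lesssim\|g\|_X+\sup_R\ell_R$. By \eqref{gX} and \eqref{lR}, $z^2\lesssim\bb^2+(\bb+\ee)z$. Thus $z\lesssim\bb+\ee$, and both claims follow.
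\end{proof}

\section{Local Solutions}\label{s:local}

\begin{proposition}\label{local}
There is $\tau>0$ such that, if \eqref{con} holds initially and $\cE(0)$ is small enough, then \eqref{max}--\eqref{vb} has a solution $[f,U]\in C([0,\tau];H^s)$ with
\[
\|f\|_S+\|U\|_{W^s}\lesssim\cE(0)^{1/2}.
\]
It is unique among solutions in $C([0,\tau];H^s)$ with $f\in S$. It preserves $F_\pm\ge0$.
\end{proposition}

\begin{proof}
\emph{The linear problem.} Let $I=[0,\tau]$, and let $\bar U$ be a field with $\|\bar U\|_{W^s}\le\epsilon$, where $\epsilon$ is small. Consider
\begin{equation}\label{lin}
\cT_{\bar U}f+Lf=\bar E\cdot v\sqrt\mu\,q_1+\tfrac q2(\bar E\cdot v)f+G,\qquad f(0)=f_0 .
\end{equation}
Put $\mathsf a=\|G\|_{L^2H^s_{1/\nu}}+\|\bar E\|_{L^2H^s}$. Suppose $f\in S$ is a solution, and let $g_\lambda=\lambda^sf_\lambda$. Lemmas \ref{comm} and \ref{smooth} give
\begin{equation}\label{zs}
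\sum_{\lambda\ge2}\|g_\lambda\|_{Z_\lambda}^2\lesssim\|f\|_S^2+\mathsf a^2 .
\end{equation}
Add the energy identities for $f$ and for the $g_\lambda$ with $\lambda\ge2$. By \eqref{pair}, the commutators contribute $O(\epsilon\|f\|_S(\|f\|_S+\mathsf a))$. We now use $L=\nu-K$, Gronwall's inequality and Lemma \ref{vder}. After absorbing $\epsilon\|f\|_S^2$ we obtain
\begin{equation}\label{linest}
\|f\|_S\lesssim\|f_0\|_s+\mathsf a .
\end{equation}
By \eqref{zs} and Lemma \ref{vder}, $f\in C(I;H^s)$.

To construct $f$, first let $\bar U$ have bounded frequencies and let $f_0,G$ be smooth with compact support. Along a characteristic, $|v|$ changes by $O(\epsilon)$. The variational equation has the form
\[
\ddot\xi=O(\jv)\xi+O(1)\dot\xi .
\]
Consequently the derivatives of the flow over a time $t\le1$ are $O(e^{\theta\jv t})$ for every $\theta>0$. This growth is beaten by the damping $\nu\mp\frac12\bar E\cdot v\gtrsim\jv$. The method of characteristics and the Duhamel series in $K$ therefore give a solution in $L^\infty H^n\cap L^2H^n_\nu$ for all $n$.

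The general case follows from \eqref{linest} by approximation and weak compactness. The $L^2$ energy estimate shows that the solution of \eqref{lin} is unique.

\emph{Iteration.} Given $[\bar f,\bar U]$, solve \eqref{lin} with $G=\Gamma(\bar f,\bar f)$. Testing against $\sqrt\mu\,q_1$ shows that the moments of $f$ satisfy $\partial_t\rho+\nabla\cdot J=0$. Hence the solution $U$ of \eqref{max} with this current and data $[E_0,B_0]$ is a field. If $\|\bar f\|_S+\|\bar U\|_{W^s}\le\epsilon$, then \eqref{gam}, \eqref{W} and \eqref{linest} yield
\[
\|f\|_S+\|U\|_{W^s}\lesssim\cE(0)^{1/2}+\epsilon^2+\tau^{1/2}\epsilon .
\]
Take $\tau$ small and $\epsilon$ a large multiple of $\cE(0)^{1/2}$. Then the map $[\bar f,\bar U]\mapsto[f,U]$ preserves this ball.

Let $[f',U']$ be the image of a second point $[\bar f',\bar U']$ of the ball. Put
\[
p=f-f',\quad V=\bar U-\bar U',\quad d=\|\bar f-\bar f'\|_X+\|V\|_{W^{1/4}},\quad\kappa=\epsilon+\tau^{1/2}.
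\]
By \eqref{gam0},
\[
\cT_{\bar U}p+Lp=G'-q\cF_V\cdot\nabla_vf',\qquad\|G'\|_{L^2L^2_{1/\nu}}\lesssim\kappa d+\epsilon\|p\|_X .
\]
Using \eqref{bil2} for $|v|\le6$ and \eqref{f1} for $|v|\ge6$, we get
\[
\int_I\iint|\cF_V\cdot\nabla_vf'|\,|p|\lesssim\epsilon d\|p\|_X .
\]
The $L^2$ energy estimate and \eqref{X} now give $\|p\|_X\lesssim\kappa d$.

Apply Lemma \ref{avg} to $p$, with $G_1=-q(\cF_{\bar U}p+\cF_Vf')$. The current of $p$ is then $O(\kappa d)$ in $L^2H^{1/4}$. By \eqref{W},
\[
\|f-f'\|_X+\|U-U'\|_{W^{1/4}}\lesssim\kappa d .
\]
So the iterates starting from zero converge to a solution in the ball.

The same estimate proves uniqueness. Indeed, any solution in the stated class lies in a small ball on a short interval starting at a time when $\cE$ is small.

\emph{Positivity.} The function $\tilde f=\mathbf m+f$ solves
\[
\cT\tilde f+(\tilde\nu-\tfrac q2E\cdot v)\tilde f=\Gamma^{\rm g}(\tilde f,\tilde f),\qquad|\tilde\nu-\nu|\lesssim\jv|f|_2,
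\]
where $\Gamma^{\rm g}$ is the gain part. Let $n=\max\{-\tilde f,0\}\le|f|$, componentwise. Then
\[
-\Gamma^{\rm g}(\tilde f,\tilde f)\le\Gamma^{\rm g}(n,\mathbf m+|f|)+\Gamma^{\rm g}(\mathbf m+|f|,n).
\]
The loss part of $\Gamma$ plainly obeys \eqref{gam0} with $\beta=0$, and hence so does $\Gamma^{\rm g}$. Testing against $-n$ and using Lemma \ref{known}, we find
\[
\frac d{dt}\|n\|^2\lesssim(1+|f|_{\infty,\nu}^2)\|n\|^2 .
\]
Thus $n$ vanishes if it does so initially.
\end{proof}

\section{Dissipation of the Fluid Part and of the Field}\label{s:diss}

In this section $[f,U]$ is a solution in the class of Theorem \ref{main}, with $\cE\le\epsilon^2$ and $\epsilon$ small. The first lemma is a version of the macroscopic estimates of \cite{G03,S,DS}. Put $\cE_x=\|\Dx^sf\|^2+\|U\|_s^2$.

\begin{lemma}\label{macro}
For every $T>0$,
\[
\int_0^T\big(\|\nabla_x\PP f\|_{s-1}^2+\|E\|^2+\|\nabla B\|_{-1}^2\big)\lesssim\sup_{[0,T]}\cE_x+\int_0^T\big(\|\Dx^sf^\perp\|^2+\cE D\big).
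\]
\end{lemma}

\begin{proof}
Call the right side $\mathsf r^2$, and let $[\![w]\!]$ be the norm of $w$ in $L^2([0,T];H^{s-1})$. Put $a=(a_++a_-)/2$ and note that $\rho=a_+-a_-$.

Let $\Pi$ and $\Xi$ be the moments of $(f_++f_-)/2$ against $(v\otimes v-\frac13|v|^2{\rm Id})\sqrt\mu$ and $\frac1{10}(|v|^2-5)v\sqrt\mu$. Like $J$, they depend only on $f^\perp$. Taking moments of \eqref{vb} gives
\begin{gather*}
\partial_ta+\nabla\cdot b=r,\qquad\partial_tb+\nabla(a+2c)=r,\qquad\partial_tc+\tfrac13\nabla\cdot b=r,\\
\partial_t\Pi_{ij}+\partial_ib_j+\partial_jb_i-\tfrac23\delta_{ij}\nabla\cdot b=r,\qquad\partial_t\Xi+\nabla c=r,\\
\partial_t\rho=r,\qquad\partial_tJ+\nabla\rho-2E=r .
\end{gather*}
Here $r$ stands for various terms with $[\![r]\!]\lesssim\mathsf r$, by \eqref{NL}.

Pair the equations for $\Xi$, $\Pi_{ij}$, $b$ and $J$ in $H^{s-1}$ with $\nabla c$, $\partial_ib_j$, $\nabla a$ and $\nabla\rho$, respectively. Integrate by parts in $t$ and $x$, and use $-(E,\nabla\rho)=\|\rho\|^2$. We obtain
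\begin{align*}
[\![\nabla c]\!]^2&\lesssim\mathsf r^2+\mathsf r[\![\nabla b]\!],&[\![\nabla b]\!]^2&\lesssim\mathsf r^2+\mathsf r([\![\nabla a]\!]+[\![\nabla c]\!]),\\
[\![\nabla a]\!]^2&\lesssim\mathsf r^2+[\![\nabla b]\!]^2+[\![\nabla c]\!]^2,&[\![\nabla\rho]\!]^2&\lesssim\mathsf r^2 .
\end{align*}
So all four quantities are $O(\mathsf r^2)$.

Pairing the equation for $J$ with $E$ in $L^2$, and using \eqref{max}, gives
\[
\int_0^T\|E\|^2\lesssim\mathsf r^2+\mathsf r\Big(\int_0^T\|\nabla B\|_{-1}^2\Big)^{1/2}.
\]
Finally, \eqref{max} implies
\begin{equation}\label{EB}
\frac d{dt}(E,\nabla\times B)=\|\nabla\times B\|^2-\|\nabla\times E\|^2-(J,\nabla\times B).
\end{equation}
Applied to $\Dx^{-1}U$, this gives $\int_0^T\|\nabla B\|_{-1}^2\lesssim\mathsf r^2+\int_0^T\|E\|^2$. The lemma follows.
\end{proof}

For the rest of the section let $1/4\le|I|\le1$. For $\lambda\ge2$, the function $g_\lambda=\lambda^sf_\lambda$ solves
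\begin{equation}\label{gl}
\cT g_\lambda=\lambda^sE_\lambda\cdot v\sqrt\mu\,q_1+\cR_\lambda,\qquad\cR_\lambda=\cC_\lambda f+\lambda^s(N-Lf)_\lambda .
\end{equation}
By \eqref{W}, $\|U\|_{W^s}\lesssim\epsilon$, so Lemma \ref{smooth} applies. Let $\bb_\lambda$, $\ee_\lambda$ and $\ell_R$ be the quantities defined there, and put
\[
\bb_\lambda'=\bb_\lambda+\lambda^s\|\jv^{-1}\cH_\lambda\|_{L^2L^2_xH^{-1}_v},\qquad y_\lambda=\lambda^s\|U_\lambda\|_{L^\infty L^2}.
\]
The next lemma recovers half a derivative of the field.

\begin{lemma}\label{obs}
There is $\lambda_0$ such that $\ee_\lambda\le\lambda^{-1/2}y_\lambda\lesssim\bb_\lambda'$ for all $\lambda\ge\lambda_0$.
\end{lemma}

\begin{proof}
We drop the index $\lambda$ and write $E,B,J,\rho,\cH$ for their dyadic pieces multiplied by $\lambda^s$. Take the Fourier transform in $x$. Let $\omega=k/|k|$, and let a subscript $\perp$ denote the component orthogonal to $\omega$. The amplitudes $W_\pm=\hat E_\perp\pm\omega\times\hat B$ satisfy
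\[
\partial_tW_\pm=\pm i|k|W_\pm-\hat J_\perp .
\]

Fix an even, nonnegative, nonzero $\gamma\in C_c^\infty(-1,1)$. Define
\[
\Psi_\pm=R\,\gamma\big(R(\omega\cdot v\pm1)\big)\,v_\perp\sqrt\mu,\qquad G_\pm=\int(\hat g\cdot q_1)\Psi_\pm\,dv .
\]
Since $\partial_t\hat g+ik\cdot v\hat g=\hat E\cdot v\sqrt\mu\,q_1-L\hat g+\hat\cH$, we have
\begin{equation}\label{G}
\partial_tG_\pm=\pm i|k|G_\pm+c_R\hat E_\perp+r_\pm .
\end{equation}
Here $c_R=2(2\pi)^{-1/2}\int R\gamma(R(\xi+1))e^{-\xi^2/2}d\xi\gtrsim1$, uniformly in $R\ge1$, and
\[
r_\pm=-i|k|\int(\hat g\cdot q_1)(\omega\cdot v\pm1)\Psi_\pm\,dv+\int\big((\hat\cH-L\hat g)\cdot q_1\big)\Psi_\pm\,dv .
\]
The function $\jv(\omega\cdot v\pm1)\Psi_\pm$ is bounded by a Gaussian and supported in a slab of width $2/R$. Each derivative costs a factor $O(R)$. Therefore
\[
\big|\langle D_v/R\rangle^{3/2}\big(\jv(\omega\cdot v\pm1)\Psi_\pm\big)\big|_2\lesssim R^{-1/2}.
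\]
It follows that $\|r_\pm\|_{L^2L^2}\lesssim\lambda^{1/2}\ell_R+C_R\bb'$.

The oscillating terms cancel in $\partial_t(G_\pm\cdot\overline{W_\pm})$. Add the two signs, use $W_++W_-=2\hat E_\perp$, and integrate in $t$ and $k$. The boundary terms are at most $C_R\bb y$. The terms $G_\pm\cdot\overline{\hat J_\perp}$ contribute at most $C_R\bb^2$. The curl-free part of $E$ is bounded in $L^2L^2$ by $C\|\rho\|_{L^2L^2}\lesssim\bb$. Hence
\[
\|E\|_{L^2L^2}^2\lesssim y(\lambda^{1/2}\ell_R+C_R\bb')+C_R\bb^2 .
\]
By \eqref{EB},
\[
\|B\|_{L^2L^2}^2\lesssim\|E\|_{L^2L^2}^2+\lambda^{-1}(y^2+\bb^2).
\]
Since $|I|\ge1/4$, the energy identity for \eqref{max} gives $y\lesssim\|[E,B]\|_{L^2L^2}+\bb$. For $\lambda\ge\lambda_0$, with $\lambda_0$ independent of $R$, we can absorb $\lambda^{-1}y^2$. This leaves
\[
\ee\le\lambda^{-1/2}y\lesssim\ell_R+C_R\bb' .
\]
Lemma \ref{smooth} gives $\ell_R^2\lesssim R^{-1}\ee^2+\bb\ee+\bb^2$. We fix $R$ so large that the term $R^{-1}\ee^2$ is absorbed. Then $\ee+\ell_R\lesssim\bb'$, and the lemma follows.
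\end{proof}

Define
\[
D^\circ=\|f^\perp\|_s^2+\|\nabla_x\PP f\|_{s-1}^2,\qquad d_I^2=D^\circ(t_0)+D^\circ(t_1)+\int_ID\,dt .
\]
Note that $D^\circ\lesssim\min\{\cE,D\}$.

\begin{proposition}\label{interval}
If $\epsilon$ is small enough, then for every $t\in I$,
\[
\sum_{\lambda\ge2}\Big|\int_{t_0}^t(\cC_\lambda f,g_\lambda)\Big|\lesssim\epsilon\,d_I^2,\qquad\sum_{\lambda\ge\lambda_0}\lambda^{2s-1}\|U_\lambda\|_{L^2L^2}^2\lesssim d_I^2 .
\]
\end{proposition}

\begin{proof}
We first estimate the velocity derivatives of $f^\perp$. We have
\[
\cT f^\perp+Lf^\perp=E\cdot v\sqrt\mu\,q_1+N-\PP(\cH-v\cdot\nabla_xf)-v\cdot\nabla_x\PP f-q\cF\cdot\nabla_v\PP f .
\]
Lemma \ref{vder} and \eqref{NL} give
\begin{equation}\label{vperp}
\frac d{dt}\|\Dv^sf^\perp\|^2+c\|\Dv^sf^\perp\|_\nu^2\lesssim\|\Dx^sf^\perp\|^2+\|\nabla_x\PP f\|^2+\|E\|^2+\cE D .
\end{equation}
In particular $\|\Dv^sf^\perp\|_{L^\infty L^2}\lesssim d_I$.

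Apply Lemma \ref{comm} to $f^\perp$. The two terms of $\cC_\lambda\PP f$ are estimated separately, by \eqref{NL} and by $\|U\|_{L^\infty}\lesssim\epsilon$. This gives
\begin{equation}\label{Csum}
\sum_{\lambda\ge2}\|\cC_\lambda f\|_{*,\lambda}^2\lesssim\epsilon^2\big(\|f^\perp\|_S^2+d_I^2\big).
\end{equation}
Together with \eqref{NL}, this shows that $\sum_{\lambda\ge2}(\bb_\lambda')^2\lesssim d_I^2+\epsilon^2\|f^\perp\|_S^2$.

For $\lambda<\lambda_0$ we have $\ee_\lambda\lesssim\|E\|_{L^2L^2}\le d_I$. For $\lambda\ge\lambda_0$ we use Lemma \ref{obs}. Then Lemma \ref{smooth} yields
\[
\sum_{\lambda\ge2}\|g_\lambda\|_{Z_\lambda}^2\lesssim d_I^2+\epsilon^2\|f^\perp\|_S^2 .
\]
On the other hand,
\[
\|f^\perp\|_S^2\lesssim d_I^2+\sum_{\lambda\ge2}\|g_\lambda\|_{L^\infty L^2}^2 .
\]
Hence $\|f^\perp\|_S\lesssim d_I$ for small $\epsilon$. The first claim now follows from \eqref{pair} and \eqref{Csum}, and the second from Lemma \ref{obs}.
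\end{proof}

\section{Global Existence}\label{s:global}

\begin{proof}[Proof of Theorem \ref{main}]
Consider a solution on $[0,T]$, $T\ge1$, with $\cE\le\epsilon^2$. Put
\[
\mathcal Q=\sup_{[0,T]}\cE+\int_0^TD\,dt .
\]
Let $n_*=\lceil2T\rceil$, so that $\theta=T/n_*\in[1/3,1/2]$. For $0<n<n_*$ choose $t_n\in[n\theta-\frac1{12},n\theta]$ such that $D^\circ(t_n)$ does not exceed its mean over that interval. Together with $0$ and $T$, these points divide $[0,T]$ into intervals $I$ with $1/4\le|I|\le1$ and
\begin{equation}\label{sumd}
\sum_Id_I^2\lesssim\mathcal Q .
\end{equation}

We add the energy identities for $[f,U]$ and for $\lambda^s[f_\lambda,U_\lambda]$, $\lambda\ge2$. The terms $(E,J)$ cancel at each frequency. Since $\PP\Gamma(f,f)=0$, \eqref{NL} gives
\[
|(N,f)|\lesssim\|N\|_{1/\nu}\|f^\perp\|_\nu+\|E\|\,\|f\|\,|\PP f|_\infty\lesssim\epsilon D .
\]
Similarly $\sum_{\lambda\ge2}|(\lambda^sN_\lambda,g_\lambda)|\lesssim\epsilon D$. The commutators in \eqref{gl} are controlled by Proposition \ref{interval} and \eqref{sumd}. By the coercivity of $L$,
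\[
\sup_{[0,T]}\cE_x+\int_0^T\|\Dx^sf^\perp\|_\nu^2\lesssim\cE(0)+\epsilon\mathcal Q .
\]
Lemma \ref{macro} gives the same bound for
\[
\int_0^T\big(\|\nabla_x\PP f\|_{s-1}^2+\|E\|^2+\|\nabla B\|_{-1}^2\big).
\]
Then \eqref{vperp} gives it for $\sup\|\Dv^sf^\perp\|^2+\int_0^T\|\Dv^sf^\perp\|_\nu^2$. Thus $\mathcal Q\lesssim\cE(0)+\epsilon\mathcal Q$.

Fix $\epsilon$ small enough to absorb the last term. The second estimate of Proposition \ref{interval} controls the high frequencies of the field. We conclude that
\begin{equation}\label{apriori}
\sup_{[0,T]}\cE+\int_0^T\mathcal D\,dt\le C\cE(0),
\end{equation}
with $C$ independent of $T$.

If $\epsilon_0$ is small, finitely many applications of Proposition \ref{local} give a solution on $[0,1]$ with $\cE\le\epsilon^2$. Whenever \eqref{apriori} holds on $[0,T]$, Proposition \ref{local} extends the solution to $[0,T+\tau]$ with $\cE\le C'\epsilon_0\le\epsilon^2$. Then \eqref{apriori} holds on the longer interval, so the solution is global. Uniqueness and positivity follow from Proposition \ref{local}.
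\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $0<\kappa\le1$. Keeping $\delta$ fixed, replace the norm $\|\cdot\|_s$ by $\|\cdot\|_s+\kappa\|\cdot\|_\sigma$, and do likewise for the other norms whose order depends on $s$. Replace the weight $\lambda^s$ by $w_\lambda=\lambda^s+\kappa\lambda^\sigma$.

The linear estimates above hold at a fixed frequency, or at each of the two orders separately. The nonlinear estimates at top order all come from \eqref{prod}, \eqref{gam} and Lemma \ref{comm}. In \eqref{prod} and \eqref{gam}, one factor of each product is a supremum norm. The proof of Lemma \ref{comm} needs only that $w_\lambda\ge\lambda^s$ and $w_\lambda/w_m\le8^\sigma(\lambda/m)^s$ for $m>\lambda/8$.

Hence Theorem \ref{main} holds in the new norms, with constants independent of $\kappa$. Choose $\kappa$ so that the data are small in these norms.
\end{proof}

\section{Failure at and Below the Threshold}\label{s:ill}

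We now prove Theorem \ref{ill}. Fix $0<s\le2$ and $0<\epsilon<1$. We will choose, in this order, a large $M$, a small $\tau_0\le\epsilon$, a large integer $n$ and a small $\varrho$. Then we let a dyadic number $\Lambda$ tend to infinity. Constants $C$ and $O(\cdot)$ depend only on $s$ and $\epsilon$. Constants in $O_*(\cdot)$ may depend on everything except $\Lambda$. Put
\[
t_*=\tau_0\Lambda^{-\alpha},\qquad\alpha=\min\{4-2s,\tfrac52-s\}.
\]

\subsection*{A resonant wave}
Let $\chi\ge0$ be a nonzero radial bump function supported in $1\le|k|\le2$. Let $\gamma\in C_c^\infty(-1,1)$ be nonnegative and equal to one near zero. With $\lambda$ running over $\Lambda,2\Lambda,\dots,2^{n-1}\Lambda$, set
\[
\psi={\rm Re}\sum_\lambda c_\lambda\int\frac{ik_1k_2}{k_3-2|k|}\,\chi(k/\lambda)\,\gamma\big(t_*(2k_3-|k|)\big)\,e^{i(k\cdot x-t|k|)}dk .
\]
This solves the wave equation. Hence
\[
E^\circ=\nabla\partial_3\psi-\partial_t^2\psi\,e_3,\qquad B^\circ=\nabla\times(\partial_t\psi\,e_3)
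\]
is a solution $U^\circ$ of Maxwell's equations in vacuum. Call its Lorentz force $\cF^\circ$.

The function $\psi$ is odd in $x_1$ and in $x_2$, so $U^\circ$ vanishes on the $x_3$-axis. At $v=2e_3$,
\[
\cF^\circ=\big(\partial_1(\partial_3+2\partial_t)\psi,\ \partial_2(\partial_3+2\partial_t)\psi,\ -(\partial_1^2+\partial_2^2)\psi\big).
\]
Thus $(2te_3,2e_3)$ is a characteristic. Along it, $\nabla_v\cF^\circ=0$ and $\nabla_x\cF^\circ=\beta(t)\Sigma$, where $\Sigma=e_1\otimes e_2+e_2\otimes e_1$ and
\[
\beta(t)=\sum_\lambda c_\lambda\int k_1^2k_2^2\,\chi\,\gamma\,\cos\big(t(2k_3-|k|)\big)\,dk .
\]
For $0\le t\le t_*$ the cosine is at least $\cos1$. We choose $c_\lambda>0$ so that each term has integral $M/n$ over $[0,t_*]$.

The support of the integrand has volume comparable to $\mathsf v_\lambda=\lambda^2\min\{\lambda,1/t_*\}$. So $c_\lambda\approx M/(nt_*\lambda^4\mathsf v_\lambda)$. The corresponding piece of $\hat U^\circ$ is $O(c_\lambda\lambda^3)$. Therefore, for $j=0,1,2$,
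\begin{gather}
t_*\|\nabla^jU^\circ\|_{L^\infty}\le\frac{CM}n\sum_\lambda\lambda^{j-1},\label{Uinf}\\
\|U^\circ(0)\|_s^2\le\frac{CM^2}{n^2}\sum_\lambda\max\Big\{\frac{\lambda^{2s-5}}{t_*^2},\frac{\lambda^{2s-4}}{t_*}\Big\}\le\frac{CM^2}{n\tau_0^2}.\notag
\end{gather}
Choose $n$ so that $\|U^\circ(0)\|_s\le\epsilon/2$.

Let $\Psi_t$ be the volume preserving flow of $\dot x=v$, $\dot v=\cF^\circ$, and let $z_0=(0,2e_3)$. The variational equation at $z_0$ is $\ddot\xi=\beta\Sigma\xi$. We take $M^2\tau_0$ small and integrate backward from $t_*$. This gives
\begin{equation}\label{jac}
D\Psi_{t_*}^{-1}=\begin{pmatrix}{\rm Id}&0\\-M\Sigma&{\rm Id}\end{pmatrix}+O(1)
\end{equation}
at $\Psi_{t_*}(z_0)$.

Let $r=\varrho/\Lambda$. By \eqref{Uinf}, for large $\Lambda$ the trajectories from the ball $|z-z_0|\le r$ stay in $|v|\le3$ up to time $t_*$. By Gronwall's inequality, along these trajectories
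\[
|D\Psi_t^{\pm1}|\le C_M,\qquad|D^2\Psi_t^{\pm1}|\le C_{M,n}\Lambda .
\]
So for small $\varrho$, \eqref{jac} holds on the whole image of the ball.

\subsection*{A wave packet}
Take $a\ge0$ smooth, supported in the unit ball of $\R^6$, with $\|a\|=1$. Put $h=\varrho r$ and
\begin{gather*}
a_r=r^{-3}a((z-z_0)/r),\qquad\varphi(t)=(a_re^{iv_1/h})\circ\Psi_t^{-1},\\
f_{0,+}=f_{0,-}=c_0\epsilon h^sa_r\big(1+\cos(v_1/h)\big),\qquad[E_0,B_0]=U^\circ(0).
\end{gather*}
For a small constant $c_0$ we have $\|f_0\|_s\le\epsilon/2$. The data are Schwartz and satisfy \eqref{con}, and $f_0\ge0$.

Suppose there is a solution with $\cE\le\epsilon^{-2}$ on $[0,\epsilon]$ and $f\in L^2L^2_\nu$. We study
\[
P(t)=(\Dv^sf_+(t),\varphi(t)).
\]
As $\varrho\to0$, $h^s\Dv^s\varphi(0)-\varphi(0)$ tends to zero in $L^2$, uniformly in $\Lambda\ge1$. Hence, for small $\varrho$,
\begin{equation}\label{P0}
|P(0)|\ge c_0\epsilon/4 .
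\end{equation}

At time $t_*$, \eqref{jac} and $M\varrho\le1$ give
\[
\|(hD_{x_2}+M)\varphi\|+h\|\Dv\varphi\|\le C .
\]
By considering separately $|hk_2|\ge M/2$ and $|hk_2|<M/2$, we see that
\[
\frac{\langle\eta\rangle}{\langle(k,\eta)\rangle}\le\min\Big\{1,\ \frac2M\big(|hk_2+M|+h\langle\eta\rangle\big)\Big\}.
\]
Plancherel's theorem and H\"older's inequality now give
\begin{equation}\label{P1}
|P(t_*)|\le C\|f(t_*)\|_sM^{-\min\{s,1\}}\le c_0\epsilon/8,
\end{equation}
where the last inequality fixes $M$. It remains to show that $P$ is almost constant.

\subsection*{The variation of $P$}
Let $V=U-U^\circ$. It solves \eqref{max}, \eqref{con} with zero data. Since $\Dv^s$ commutes with the force term, $P'=I_1+I_2+I_3$, where
\begin{align*}
I_1&=\big([v\cdot\nabla_x,\Dv^s]f_++\Dv^s(E\cdot v\sqrt\mu-(Lf)_+),\varphi\big),\\
I_2&=(N_+,\Dv^s\varphi),\qquad I_3=(\Dv^sf_+,\cF_V\cdot\nabla_v\varphi).
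\end{align*}
The function $\varphi(t)$ has norm one. It is supported in $|v|\le3$ and in a ball of radius $O_*(1/\Lambda)$, whose projection to $\R^3_x$ we call $\mathcal B$. Also $|\nabla^j\varphi|=O_*(\Lambda^{3+j})$ for $j\le2$. Therefore
\begin{equation}\label{phi}
\begin{gathered}
\|\nabla\varphi\|=O_*(\Lambda),\qquad|\nabla_v\varphi|_\infty=O_*(\Lambda^{5/2}),\\
|\jv\Dv^s\varphi|_\infty=O_*(\Lambda^{s+3/2}).
\end{gathered}
\end{equation}

If $s\ge1$, then $|I_1|\le C$. If $s<1$, we move $\nabla_x$ onto $\varphi$ and get $I_1=O_*(\Lambda)$; in this case $t_*\Lambda\to0$. In both cases
\[
\int_0^{t_*}|I_1|\le C\tau_0+o(1).
\]

For $I_2$ we use $|\jv^{-1}\Gamma(f,f)|_2\le C|f|_2^2$. This is immediate for the loss term. For the gain term, apply the Cauchy-Schwarz inequality in $(u,\omega)$, use $\int|v-u|^2\mu(u)du\le C\jv^2$, and change variables to $(v',u')$. Thus
\begin{equation}\label{I2}
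|I_2|\le O_*(\Lambda^{s+3/2})\int_{\mathcal B}\big(|f|_2^2+|E|^2\big)dx .
\end{equation}

\emph{The case $s\le3/2$.} Here $t_*=\tau_0\Lambda^{s-5/2}$. Let $s'=\max\{s-\frac14,0\}$. The Sobolev and H\"older inequalities give
\[
\|w\|_{L^2(\mathcal B)}\le O_*(\Lambda^{-s'})\|w\|_s .
\]
By \eqref{max}, $\|V\|_s\le Ct_*$ on $[0,t_*]$. From \eqref{phi} and \eqref{I2} we obtain
\begin{align*}
\int_0^{t_*}|I_2|&=O_*(t_*\Lambda^{s+3/2-2s'})=O_*(\Lambda^{-1/2}),\\
\int_0^{t_*}|I_3|&=O_*(t_*^2\Lambda^{5/2-s'})=O_*(\Lambda^{-3/4}).
\end{align*}

\emph{The case $3/2<s\le2$.} Here $t_*=\tau_0\Lambda^{2s-4}$. The $L^2$ norm of the data is $O_*(\Lambda^{-s})$. By \eqref{gam0},
\[
\frac d{dt}\big(\|f\|^2+\|U\|^2\big)+c\|f\|_\nu^2\le C\|f\|^2+C\big(|f|_\infty+\|E\|_{L^\infty}\big)\|f\|_\nu^2 .
\]
By interpolation with the $H^s$ bound, $|f|_\infty+\|E\|_{L^\infty}$ is small as long as the $L^2$ norm is small. A continuity argument gives, on $I=[0,t_*]$,
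\[
\|[f,U]\|_{L^\infty L^2}+\|f\|_{L^2L^2_\nu}=O_*(\Lambda^{-s}).
\]
By \eqref{I2}, $\int_I|I_2|=O_*(\Lambda^{3/2-s})$.

Lemma \ref{avg} gives $\|J\|_{L^2H^{1/4}}=O_*(\Lambda^{-s})$, while $\|J\|_{L^2H^s}\le C$. Since $s/(s-\frac14)>1$, interpolation yields, for some small $\delta>0$,
\[
\|J\|_{L^2H^{1+\delta}}=O_*(\Lambda^{1-s-\delta}),\qquad\|\rho\|_{L^\infty H^{3/4+\delta}}=O_*(\Lambda^{3/4+\delta-s}).
\]
By \eqref{str}, used with $\delta/2$, and by \eqref{W},
\[
\|V\|_{L^1L^\infty}\le Ct_*\|J\|_{L^2H^{1+\delta}}+Ct_*^{1/2}\|\rho\|_{L^\infty H^{3/4+\delta}} .
\]
Hence
\[
\int_I|I_3|\le O_*(\Lambda)\|V\|_{L^1L^\infty}=O_*(\Lambda^{s-2-\delta}+\Lambda^{\delta-1/4}).
\]

In both cases $|P(t_*)-P(0)|\le C\tau_0+o(1)$ as $\Lambda\to\infty$. If $C\tau_0<c_0\epsilon/16$ and $\Lambda$ is large, this contradicts \eqref{P0} and \eqref{P1}. The proof of Theorem \ref{ill} is complete.\qed

\end{document}
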